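\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbf V}
\newcommand{\M}{\mathbf M}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator*{\einf}{ess\,inf}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Two-weight inequalities of weak $(1,q)$-type]{Two-weight inequalities of weak $(1,q)$-type for singular and fractional integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the pairs of weights for which
$$\Vert Tf\Vert_{L^{q,\infty}(\sigma)}\le C\int |f|\,v\,dx,\qquad 0<q\le 1,$$
where $T$ is the Hilbert transform, the vector Riesz transform, or a fractional integral.

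For $q=1$ this solves the endpoint problem of Muckenhoupt and Wheeden. The criterion consists of a pointwise maximal condition and one testing condition on cubes. Under the maximal condition, it applies to every Calder\'on--Zygmund singular integral. It follows that the Muckenhoupt--Wheeden conjecture, which is false as stated, becomes true once the maximal singular integral of the weight is added to its maximal function.

For $q<1$ the criterion is the weak integrability of an explicit potential.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two-weight inequality of weak $(1,q)$-type,
\begin{equation}\label{main}
\Vert Tf\Vert_{L^{q,\infty}(\sigma)}\le \varkappa\int_{\R^n}|f|\,v\,dx,\qquad 0<q\le 1,
\end{equation}
where $\sigma$ and $v$ are arbitrary weights, and $T$ is a singular or fractional integral.

Quinn and Verbitsky \cite{QV} solved this problem for $v\equiv1$ and $q<1$, when the kernel is nonnegative, quasi-symmetric, and obeys a weak maximum principle. Their criterion is $T\sigma\in L^{\frac q{1-q},\infty}(\sigma)$. The maximum principle is lost if a general weight $v$ is present, or if the kernel changes sign.

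The best known instance of this difficulty is the endpoint $q=1$. Muckenhoupt and Wheeden conjectured that, for the Hilbert transform, the necessary condition $M\sigma\le Cv$ is also sufficient, where $M$ is the Hardy--Littlewood maximal operator. Reguera and Thiele \cite{RT} disproved this. To our knowledge, no characterization has been found since.

We show that what is missing is a single testing condition. The Hilbert transform satisfies \eqref{main} with $q=1$ if and only if $M\sigma\le Cv$ a.e.\ and, for every interval $I$,
$$
\int_I\ \sup_{0<r<R\le \dist(x,\partial I)}\Bigg(\frac{\big|\int_{r\le|z-x|<R}\frac{\sigma(z)}{z-x}\,dz\big|}{\einf_{|y-x|<r}v(y)}\Bigg)^2\sigma(x)\,dx\le C\,\sigma(I).
$$
Theorem \ref{thm1} gives the corresponding result in all dimensions, for singular and fractional integrals. No doubling or energy condition is imposed. One consequence is the estimate
$$
\Vert Tf\Vert_{L^{1,\infty}(\sigma)}\le C\int|f|\,(M\sigma+T^\sharp\sigma)\,dx
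$$
for every weight $\sigma$, where $T^\sharp$ is the maximal truncation of the transpose of $T$.

From this estimate we then derive a characterization of \eqref{main} for $0<q<1$ (Theorem \ref{thm2}).

\section{Singular and Fractional Integral Operators}

\subsection{Weak-Type $(1,1)$-Inequality}
Let $0\le\alpha<n$ and $d=n-\alpha$. For bounded, compactly supported $f$, put
$$T_\varepsilon f(x)=\int_{|x-y|\ge\varepsilon}K(x,y)f(y)\,dy,\qquad Tf=\lim_{\varepsilon\to0}T_\varepsilon f .$$
Inequality \eqref{main} is understood for such $f$. The kernel is real and satisfies, for some $0<\delta\le1$ and all $|x-x'|\le|x-y|/2$,
\begin{equation}\label{kernel}
\begin{gathered}
|K(x,y)|\le C|x-y|^{-d},\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le C\,|x-x'|^\delta|x-y|^{-d-\delta}.
\end{gathered}
\end{equation}
We consider two classes of operators:
\begin{itemize}
\item[(S)] \emph{singular integrals}: $\alpha=0$, the limit $Tf$ exists a.e., and $T$ is bounded on $L^2(dx)$;
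\item[(F)] \emph{fractional integrals}: $0<\alpha<n$ and $K(x,y)=|x-y|^{-d}$.
\end{itemize}
Finite systems of operators of class (S) are also allowed. Then $K$ is vector valued, and the proofs apply to each component. We call $T$ \emph{elliptic} if $|K(x,y)|\ge c|x-y|^{-d}$. The Hilbert transform, the vector Riesz transform, the Beurling transform and all fractional integrals are elliptic. Constants $C,c$ depend only on $n$, $q$ and $T$.

The weight $\sigma\ge0$ is locally integrable and not a.e.\ zero. We identify it with the measure $\sigma\,dx$, and write $\sigma_E=\chi_E\sigma$. The weight $v$ is measurable, may take the value $+\infty$, and is not a.e.\ infinite. Balls are open. We put
$$v(x,r)=\einf_{B(x,r)}v,\qquad v_*(x)=\lim_{r\to0}v(x,r),$$
and assume $v(x,r)>0$, as is automatic under \eqref{A} below. The function $v_*$ is lower semicontinuous, $v_*\le v$ a.e., and $v(x,r)=\inf_{B(x,r)}v_*$.

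For a locally integrable $\mu$, again viewed as a measure, let
$$
S_{r,R}\mu(x)=\int_{r\le|z-x|<R}K(z,x)\,d\mu(z),\qquad T^\sharp\mu=\sup_{0<r<R<\infty}|S_{r,R}\mu|,
$$
and $M_\alpha\mu(x)=\sup_{r>0}r^{-d}|\mu|(B(x,r))$. We introduce the potential
\begin{equation}\label{V}
\V\mu(x)=\sup_{0<r<R<\infty}\frac{|S_{r,R}\mu(x)|}{v(x,r)} .
\end{equation}
It is lower semicontinuous, since $S_{r,R}\mu$ is continuous and $v(\cdot,r)$ is upper semicontinuous. For a cube $Q$, we define $\V_Q\mu$ in the same way, using only those $R$ for which $B(x,R)\subset Q$.

The weak-type $(1,1)$-inequality for $M_\alpha$ is equivalent to
\begin{equation}\label{A}
M_\alpha\sigma\le A\,v\quad\text{a.e.}
\end{equation}
(see \cite{FS} for $\alpha=0$). This condition is not sufficient for dyadic singular integrals \cite{R}, for the Hilbert transform \cite{RT}, for singular integrals in higher dimensions \cite{CS}, or for fractional integrals \cite{CPSS}. Sufficient conditions with larger maximal operators, and limits on how far they can be improved, appear in \cite{P}, \cite{DLR}, \cite{CLO}. Sharp bounds for $A_1$ weights are in \cite{LOP}, \cite{LNO}. Testing characterizations are known when $L^1$ is replaced by $L^p$, $p>1$: see \cite{Sa} for fractional integrals, \cite{LSU} for maximal singular integrals, and \cite{LSSU}, \cite{L} for the Hilbert transform in $L^2$.

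\begin{theorem}\label{thm1}
Let $T$ be of class {\rm(S)} or {\rm(F)}, and assume \eqref{A}. The conditions below are equivalent.
\begin{enumerate}
\item Inequality \eqref{main} holds with $q=1$ and some constant $\varkappa$.
\item There is a constant $\tau$ such that
$$\int_Q(\V_Q\sigma)^2\,d\sigma\le\tau^2\sigma(Q)\quad\text{for all cubes }Q.$$
\item There is a constant $\gamma$ such that, for all bounded Borel sets $E$,
$$\sigma(\{x\in E\colon \V\sigma_E(x)>j\gamma\})\le2^{-j}\sigma(E),\qquad j=1,2,\ldots.$$
\end{enumerate}
The optimal constants satisfy $A+\varkappa\approx A+\tau\approx A+\gamma$.

If $T$ is elliptic, then {\rm(1)} implies \eqref{A} with $A=C\varkappa$. Thus, for an arbitrary pair of weights, {\rm(1)} holds if and only if both \eqref{A} and {\rm(2)} hold.
\end{theorem}

\begin{remark}
For a non-elliptic operator, such as a single Riesz transform with $n\ge2$, we do not claim that \eqref{A} is necessary. In that case the theorem describes the pairs for which $T$ and $M$ are both of weak type $(1,1)$.
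\end{remark}

\begin{cor}\label{cor}
For every weight $\sigma$, inequality \eqref{main} holds with $q=1$, $\varkappa\le C$, and $v$ equal to
$$w=M_\alpha\sigma+T^\sharp\sigma .$$
\end{cor}

The proofs use the following classical facts.
\begin{itemize}
\item The operators $M_\alpha$ and $T^\sharp$ map $L^1(dx)$ to $L^{n/d,\infty}(dx)$. In case (S) they are bounded on $L^2(dx)$. See \cite{St}.
\item From any family of balls centered at the points of a bounded set, one can extract a countable cover of that set with overlap at most $C_n$ (Besicovitch). The centered maximal operator $M_\sigma$, formed with $\sigma$-averages over balls, is bounded on $L^2(\sigma)$. See \cite{M}.
\item There are $2^n$ dyadic lattices such that each ball $B(x,s)$ lies in a cube of one of them with side length at most $12s$. See \cite{HP}.
\end{itemize}

\subsection{The Testing Condition}
Put
$$
\theta_\mu(x,r)=\sup_{s\ge r}\frac{|\mu|(B(x,s))}{s^d},\qquad \theta=\theta_\sigma,\qquad
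\M\sigma(x)=\sup_{r>0}\frac{\sigma(B(x,r))}{r^d\,v(x,r)} .
$$
Since $v(x,r)$ is nonincreasing in $r$, whenever it is finite we have
\begin{equation}\label{theta}
\theta(x,r)\le \M\sigma(x)\,v(x,r).
\end{equation}
Also $\theta_{h\sigma}(x,r)\le\theta(x,r)M_\sigma h(x)$. Under \eqref{A} we have $\M\sigma\le2^dA$, because $B(x,r)\subset B(y,2r)$ for $y\in B(x,r)$.

\begin{lemma}\label{shift}
Suppose $r<R$, $|x-x'|\le\Lambda r$, and $r'/r,\ R'/R\in[\Lambda^{-1},\Lambda]$. Then $\theta_\mu(x',r')\approx\theta_\mu(x,r)$ and
$$|S_{r,R}\mu(x)-S_{r',R'}\mu(x')|\le C\,\theta_\mu(x,r),$$
with constants depending also on $\Lambda$. For finite $\mu$ we may take $R=R'=\infty$.
\end{lemma}

\begin{proof}
The first assertion follows by enlarging balls. In either integral, the points $z$ with $|z-x|\le Cr$ or $|z-x|\approx R$ contribute at most $C\theta_\mu(x,r)$, by the size estimate in \eqref{kernel}. The remaining parts are taken over the same set. By the smoothness estimate, they differ by at most $C\sum_{j\ge0}2^{-j\delta}\theta_\mu(x,r)$.
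\end{proof}

In particular, $|S_{r,R}\sigma(x)|\le Cw(y)$ for all $y\in B(x,r)$. Therefore, unless $w=\infty$ a.e.,
\begin{equation}\label{pairw}
\text{the pair $(\sigma,w)$ satisfies \eqref{A} with $A=1$, and (2) with $\tau\le C$.}
\end{equation}
So Corollary \ref{cor} follows from Theorem \ref{thm1}.

The main step is a $T1$ theorem for the operator $\V$. Stopping cubes and martingale differences with respect to $\sigma$ are used as in nonhomogeneous Calder\'on--Zygmund theory \cite{NTV2}. Here we stop when the infimum of $v$ passes a power of $2$. Between two stops, \eqref{A} bounds the density of $\sigma$, so the unweighted $L^2$ theory applies.

\begin{prop}\label{T1}
Assume \eqref{A} and condition {\rm(2)}. If $|h|\le\chi_H$ and $\sigma(H)<\infty$, then
$$\Vert\V(h\sigma)\Vert_{L^2(\sigma)}\le C(A+\tau)\,\sigma(H)^{1/2}.$$
\end{prop}

\begin{proof}
Fix a large power $L$ of $2$. We restrict the supremum in \eqref{V} to $R\le L/24$, and use only dyadic cubes $I$ with side length $\ell(I)\le L$. The bounds will not depend on $L$, so we can let $L\to\infty$ at the end. Let $c_I$ be the center of $I$. Let $\av hI$ be the $\sigma$-average of $h$ over $I$, taken to be $0$ if $\sigma(I)=0$.

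\smallskip
\emph{Case} (F). We may assume $h\ge0$. For each lattice and each $j\ge0$, let $\mathcal P_j$ be the family of maximal cubes with $\av hP>2^{-j-1}$. Then $\sum_{P\in\mathcal P_j}\sigma(P)\le2^{j+1}\sigma(H)$. We have
$$S_{r,R}(h\sigma)(x)\le C\sum_{s\in2^{\mathbb Z},\ r<s\le2R}s^{-d}\int_{B(x,s)}h\,d\sigma .$$
For each nonzero term, choose a dyadic cube $I$ with $B(x,s)\subset I\subset B(x,Cs)$, and then $j$ with $2^{-j-1}<\av hI\le2^{-j}$. The cube $I$ lies in the cube $P\in\mathcal P_j$ of its lattice that contains $x$. Let $\rho=\dist(x,\partial P)$. The terms with a given lattice and a given $j$ add up to at most
\begin{align*}
2^{-j}\sum_{s\in2^{\mathbb Z},\ r<s\le\rho}s^{-d}\sigma(B(x,Cs))&\le C2^{-j}\big(\theta(x,r)+S_{r,\rho}\sigma(x)\big)\\
&\le C2^{-j}v(x,r)\big(A+\V_P\sigma(x)\big).
\end{align*}
By (2), the function $\sum_{P\in\mathcal P_j}(A+\V_P\sigma)\chi_P$ has $L^2(\sigma)$-norm at most $C(A+\tau)2^{j/2}\sigma(H)^{1/2}$. Summing over $j$ and over the lattices gives the result.

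\smallskip
\emph{Case} (S). We prove the bound with $\Vert h\Vert=\Vert h\Vert_{L^2(\sigma)}$ in place of $\sigma(H)^{1/2}$. Throughout this case, $\Vert\cdot\Vert$ denotes the norm of $L^2(\sigma)$.

\emph{Step 1: stopping cubes.} Fix a lattice. Say that $I$ has \emph{level} $k\in\mathbb Z$ if the minimum of $v_*$ over the closed cube $3I$ lies in $(2^k,2^{k+1}]$. If this minimum is infinite, the level is $\infty$. Levels do not decrease when we pass to subcubes.

Let $F$ be a maximal cube of finite level $k$. Let $\mathcal J(F)$ be the family of its maximal subcubes of level greater than $k$. Define functions $g_F$ and $\tilde\sigma$, both zero off $F$, by
\begin{align*}
g_F&=\av hJ-\av hF, & \tilde\sigma&=\sigma(J)/|J| &&\text{on each } J\in\mathcal J(F),\\
g_F&=h-\av hF, & \tilde\sigma&=\sigma &&\text{on the rest of } F.
\end{align*}
By \eqref{A}, every cube $I$ of level $k$ satisfies $\sigma(I)\le CA2^k|I|$. Apply this to the parents of the cubes $J$, and use Lebesgue's differentiation theorem on the rest of $F$. We obtain
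\begin{equation}\label{density}
\tilde\sigma\le CA2^k\quad\text{a.e.}
\end{equation}
Let $\Delta_Ih=\sum_{I'}\av h{I'}\chi_{I'}-\av hI\chi_I$, where $I'$ runs over the dyadic children of $I$. These functions are orthogonal in $L^2(\sigma)$, and $g_F$ is the sum of $\Delta_Ih$ over the cubes $I\subset F$ of level $k$. Hence
\begin{equation}\label{orth}
\sum_F\Vert g_F\Vert^2\le\sum_I\Vert\Delta_Ih\Vert^2\le\Vert h\Vert^2 .
\end{equation}
With $f_F=g_F\tilde\sigma$, we have the decomposition
\begin{equation}\label{decomp}
h\sigma=\av hF\,\sigma+f_F+\sum_{J\in\mathcal J(F)}\mu_J\quad\text{on }F,
\end{equation}
where $\mu_J=\big[(h-\av hJ)\sigma+g_F(\sigma-\tilde\sigma)\big]\chi_J$. Both terms of $\mu_J$ have integral zero.

\emph{Step 2: two majorants.} For $J\in\mathcal J(F)$, put
$$e_J=\int_J|g_F|\,d\sigma+\sum_{I\subset J}\Big(\frac{\ell(I)}{\ell(J)}\Big)^\delta\Vert\Delta_Ih\Vert_{L^1(\sigma)},$$
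and let
$$W_F(y)=T^\sharp f_F(y)+M_0f_F(y)+\sum_{J\in\mathcal J(F)}\frac{e_J\,\ell(J)^\delta}{(\ell(J)+|y-c_J|)^{n+\delta}} .$$
The integral of the last sum against a function $\varphi\ge0$ is at most $C\sum_Je_J\inf_JM_0\varphi$. Since the cubes $J$ are disjoint, duality gives
$$\int W_F^2\,dy\le C\int f_F^2\,dy+C\sum_{J\in\mathcal J(F)}\frac{e_J^2}{|J|}.$$
Note that $\sum_{I\subset J}(\ell(I)/\ell(J))^\delta\sigma(I)\le C\sigma(J)$. By the Cauchy--Schwarz inequality and \eqref{density},
$$\int W_F^2\,dy\le CA2^k\Big(\Vert g_F\Vert^2+\sum_{J\in\mathcal J(F)}\sum_{I\subset J}\Big(\frac{\ell(I)}{\ell(J)}\Big)^\delta\Vert\Delta_Ih\Vert^2\Big).$$
Define $U_F=2^{-k}\inf_JW_F$ on each $J\in\mathcal J(F)$, $U_F=2^{-k}W_F$ on the rest of $F$, and $U_F=0$ elsewhere. Then
$$\Vert U_F\Vert^2\le4^{-k}\int W_F^2\,\tilde\sigma\,dy\le CA2^{-k}\int W_F^2\,dy .$$
A given cube $J$ belongs to at most one family $\mathcal J(F)$, and $\sum_{J\supset I}(\ell(I)/\ell(J))^\delta\le C$. So \eqref{orth} yields $\sum_F\Vert U_F\Vert^2\le CA^2\Vert h\Vert^2$. Let $U$ be the supremum of $U_F$ over all $F$ in all the lattices. Then
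\begin{equation}\label{U}
\Vert U\Vert\le CA\Vert h\Vert .
\end{equation}

Next, let $\Pi=\sup_I|\av hI|\,\chi_I\V_I\sigma$, where $I$ runs over all the lattices. In each lattice, let $\mathcal P_j$ now denote the maximal cubes with $\av{|h|}P>2^j$, $j\in\mathbb Z$. Since $\V_I\sigma\le\V_P\sigma$ for $I\subset P$, condition (2) and the dyadic maximal theorem give
\begin{equation}\label{Pi}
\Vert\Pi\Vert^2\le\sum_{\text{lattices}}\ \sum_j4^{j+1}\sum_{P\in\mathcal P_j}\tau^2\sigma(P)\le C\tau^2\Vert h\Vert^2 .
\end{equation}

\emph{Step 3: the pointwise bound.} Fix $x$ and $r<R\le L/24$ with $v(x,r)<\infty$. Let $\rho_k(z)$ be the distance from $z$ to $\{v_*\le2^k\}$, equal to $\infty$ if this set is empty. Put
$$r_k=\max(r,\rho_{k+1}(x)),\qquad R_k=\min(R,\rho_k(x)).$$
The nonempty intervals $[r_k,R_k)$ form a finite partition of $[r,R)$. For each of them,
\begin{equation}\label{levels}
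2^k\le v(x,r),\qquad v(x,s)\le2^{k+1}\ \text{ for }s>r_k,\qquad\theta(x,r_k)\le CA2^k .
\end{equation}
We claim that
\begin{equation}\label{claim}
|S_{r_k,R_k}(h\sigma)(x)|\le C2^k\,(AM_\sigma h+\Pi+U)(x).
\end{equation}
Summing over $k$ then gives $\V(h\sigma)\le C(AM_\sigma h+\Pi+U)$, and the proposition follows from \eqref{U} and \eqref{Pi}.

Let $b=R_k/(25\sqrt n)$. If $b<4r_k$, then \eqref{claim} follows from the size of the kernel and \eqref{levels}. Otherwise, let $\phi$ be the continuous function that vanishes off $(r_k,b)$, equals $1$ on $[2r_k,b/2]$, and is linear on the two remaining intervals. Put $\psi(z)=\phi(|z-x|)K(z,x)$. By the same size estimate,
$$\Big|S_{r_k,R_k}(h\sigma)(x)-\int\psi h\,d\sigma\Big|\le CA2^kM_\sigma h(x).$$

Choose a dyadic cube $I\supset B(x,b)$ with $\ell(I)\le12b$. The closed cube $3I$ lies in $B(x,R_k)$, where $v_*>2^k$. Also, $I$ contains a point where $v_*\le2^{k+1}$. Hence $I$ has level $k$. Let $F\supset I$ be the maximal cube of this level. We integrate the three terms of \eqref{decomp} against $\psi$.

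The integral $\int\psi\,d\sigma$ is an average of quantities $S_{s,s'}\sigma(x)$ with $r_k<s<s'<b$. Since $B(x,b)\subset F$, \eqref{levels} gives
$$\Big|\av hF\int\psi\,d\sigma\Big|\le2^{k+1}|\av hF|\,\V_F\sigma(x)\le2^{k+1}\Pi(x).$$

For $J\in\mathcal J(F)$ we have $v_*>2^{k+1}$ on $3J$. So every $z\in J$ satisfies
$$\ell(J)\le\rho_{k+1}(z)\le r_k+|z-x| .$$
Thus $\ell(J)\le D_J$, where $D_J=r_k+\dist(x,J)$. If $x$ lies in some $J\in\mathcal J(F)$, let $y$ be any point of that cube; otherwise let $y=x$. In both cases $|y-x|\le\sqrt n\,r_k$. Lemma \ref{shift} therefore gives
$$\Big|\int\psi f_F\,dz\Big|\le T^\sharp f_F(y)+CM_0f_F(y).$$

Finally, \eqref{kernel} and the inequality $\ell(J)\le D_J$ imply
$$|\psi(z)-\psi(z')|\le C|z-z'|^\delta D_J^{-n-\delta},\qquad z,z'\in J .$$
Write $(h-\av hJ)\chi_J=\sum_{I'\subset J}\Delta_{I'}h$. In the term with $\Delta_{I'}h$, subtract $\psi(c_{I'})$ from $\psi$. In the term $g_F(\sigma-\tilde\sigma)\chi_J$, subtract $\psi(c_J)$. This gives
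$$\Big|\int\psi\,d\mu_J\Big|\le\frac{Ce_J\,\ell(J)^\delta}{D_J^{n+\delta}}\le\frac{Ce_J\,\ell(J)^\delta}{(\ell(J)+|y-c_J|)^{n+\delta}} .$$
So the last two terms of \eqref{decomp} contribute at most $CW_F(y)$. Taking the infimum over $y$, we bound them by $C2^kU_F(x)$. This proves \eqref{claim}.
\end{proof}

\subsection{Sums of Point Masses}
Given finitely many points $y_i$, radii $\rho_i>0$ and real numbers $a_i$, put
\begin{equation}\label{Phi}
\Phi(x)=\sum_ia_iK(x,y_i)\,\chi_{\{|x-y_i|\ge\rho_i\}} .
\end{equation}
The reduction of weak-type inequalities to point masses goes back to de Guzm\'an \cite{G}. The choice of the sets $E_i$ in part (b) below is a device of Nazarov, Treil and Volberg \cite{NTV1}.

\begin{lemma}\label{points}
Assume \eqref{A} and condition {\rm(2)} of Theorem \ref{thm1}.

{\rm(a)} Let $E_i\subset B(y_i,2\rho_i)$ be disjoint sets with union $E$, and suppose $|a_i|v(y_i,\rho_i)\le t\,\sigma(E_i)$ for all $i$. Then, for every set $H$ of finite measure,
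$$\int_H|\Phi|\,d\sigma\le C(A+\tau)\,t\,\sigma(E)^{1/2}\sigma(H)^{1/2}.$$

{\rm(b)} For arbitrary $y_i,\rho_i,a_i$,
$$\Vert\Phi\Vert_{L^{1,\infty}(\sigma)}\le C(A+\tau)\sum_i|a_i|\,v(y_i,\rho_i).$$
\end{lemma}

\begin{proof}
(a) With $h=\chi_H\operatorname{sgn}\Phi$, the integral equals $\sum_ia_iS_{\rho_i,\infty}(h\sigma)(y_i)$. For $z\in E_i$ we have $B(y_i,\rho_i)\subset B(z,3\rho_i)$. By Lemma \ref{shift},
\begin{align*}
|S_{\rho_i,\infty}(h\sigma)(y_i)|&\le|S_{3\rho_i,\infty}(h\sigma)(z)|+C\theta_{h\sigma}(z,3\rho_i)\\
&\le v(y_i,\rho_i)\,\big(\V(h\sigma)+CAM_\sigma h\big)(z).
\end{align*}
Average over $E_i$ and sum over $i$. The result is at most $t\int_E(\V(h\sigma)+CAM_\sigma h)\,d\sigma$, and Proposition \ref{T1} applies.

(b) We may assume that $a_i\ne0$ and that the right-hand side is finite. Given $\lambda>0$, put $t=\lambda/(A+\tau)$ and $m_i=|a_i|v(y_i,\rho_i)/t$. We must show that $\sigma(\{|\Phi|>\lambda\})\le C\sum m_i$. This is clear if $\sum m_i\ge\sigma(\R^n)$.

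Otherwise, by continuity, we can choose radii $r_1,r_2,\ldots$ in turn so that the sets $E_i=B(y_i,r_i)\setminus\bigcup_{j<i}B(y_j,r_j)$ have measure $m_i$. Replacing each $\rho_i$ by $\max(\rho_i,r_i)$ does not change $\Phi$ outside $E=\bigcup E_i$, and makes (a) applicable. If $H\subset\{|\Phi|>\lambda\}\setminus E$ has finite measure, then (a) gives $\sigma(H)\le C\sigma(E)$. Since $\sigma(E)=\sum m_i$, we are done.
\end{proof}

The next lemma shows that the infimum of the weight $w$ of Corollary \ref{cor} over a ball depends only on the larger scales.

\begin{lemma}\label{large}
For all $x$ and $r$,
$$w(x,r)\le C\Big(\theta(x,r)+\sup_{r\le s<R}|S_{s,R}\sigma(x)|\Big).$$
\end{lemma}

\begin{proof}
Let $\beta$ be the expression in parentheses, and let $y\in B(x,r)$. By Lemma \ref{shift}, radii at least $r$ contribute at most $C\beta$ to $w(y)$. Smaller radii involve only $\mu=\sigma_{B(x,2r)}$, whose mass is at most $(2r)^d\beta$. Thus $w(y)\le C\beta+M_\alpha\mu(y)+T^\sharp\mu(y)$. By the unweighted weak-type estimates, $M_\alpha\mu+T^\sharp\mu\le C\beta$ on at least half of $B(x,r)$.
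\end{proof}

We now turn to necessary conditions. The idea is to stop at the largest scale at which $\V\sigma$ is large. Then \eqref{pairw} supplies the extra integrability needed to turn a weak-type bound into a bound for an integral.

\begin{lemma}\label{nec}
Suppose \eqref{main} holds for some $0<q\le1$.

{\rm(a)} The functions $\sum_ia_iK(\cdot,y_i)$ and $\max_i|a_iK(\cdot,y_i)|$ have $L^{q,\infty}(\sigma)$-norm at most $C\varkappa\sum_i|a_i|v_*(y_i)$.

{\rm(b)} There is $\eta>0$, depending only on $n$ and $T$, with the following property. If $\sigma$ has compact support, $t>0$, and $Z=\{\V\sigma>t\}\cap\{\M\sigma\le\eta t\}$, then
$$\sigma(Z)\le\frac{C\varkappa}t\,\sigma(\R^n)\quad\text{for }q=1,\qquad\sigma(Z)\le\Big(\frac{C\varkappa}t\Big)^{\frac q{1-q}}\quad\text{for }q<1.$$
\end{lemma}

\begin{proof}
(a) We may assume $v_*(y_i)<\infty$. The set $B(y_i,\varepsilon)\cap\{v<v_*(y_i)+\varepsilon\}$ has positive Lebesgue measure. Let $f_i$ be its indicator, normalized to have integral $1$. Apply \eqref{main} to $\sum a_if_i$, let $\varepsilon\to0$, and use Fatou's lemma. This bounds the sum.

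For independent random signs and fixed $x$, we have $|\sum\pm a_iK(x,y_i)|\ge\max_i|a_iK(x,y_i)|$ with probability at least $1/2$. Averaging the bound for the sum over the signs, we bound the maximum.

(b) Assume $\sigma(Z)>0$, and let $x\in Z$. Since $S_{r,R}=S_{r,\infty}-S_{R,\infty}$ and $v(x,R)\le v(x,r)$, there are radii $r$ with
\begin{equation}\label{big}
|S_{r,\infty}\sigma(x)|>\tfrac t2\,v(x,r).
\end{equation}
These radii form a bounded set, because $\sigma$ has compact support. Choose one, $r=r(x)$, that exceeds half of their supremum.

Then $|S_{s,\infty}\sigma(x)|\le\frac t2v(x,r)$ for $s\ge2r$. Also $\theta(x,r)\le\eta t\,v(x,r)$ by \eqref{theta}, which takes care of $r\le s<2r$. Lemma \ref{large} gives
\begin{equation}\label{wv}
w(x,r)\le Ct\,v(x,r).
\end{equation}

By Besicovitch's theorem, there are finitely many balls $B_i=B(x_i,3r_i)$, with $x_i\in Z$, $r_i=r(x_i)$ and overlap at most $C_n$, whose union $E$ has measure $m\ge\sigma(Z)/2$. Split $E$ into disjoint sets $E_i\subset B_i$. Put $v_i=v(x_i,r_i)$ and $\rho_i=2r_i$. Choose $y_i\in B(x_i,r_i)$ with $v_*(y_i)\le2v_i$. Then
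$$B(x_i,r_i)\subset B(y_i,\rho_i)\subset B_i\subset B(y_i,2\rho_i).$$
If $\eta$ is small, \eqref{big} and Lemma \ref{shift} give $|S_{\rho_i,\infty}\sigma(y_i)|\ge tv_i/4$. Let $a_i=\pm\sigma(E_i)/v_i$, with the sign of $S_{\rho_i,\infty}\sigma(y_i)$. The function \eqref{Phi} then satisfies
\begin{equation}\label{lower}
\int\Phi\,d\sigma=\sum_ia_iS_{\rho_i,\infty}\sigma(y_i)\ge\frac{tm}4 .
\end{equation}

At each point, $\Phi$ differs from $\sum a_iK(\cdot,y_i)$ by at most $C_n$ terms. So part (a) gives
\begin{equation}\label{weak}
\sigma(\{|\Phi|>\lambda\})\le(C\varkappa m/\lambda)^q .
\end{equation}
By \eqref{wv}, $|a_i|w(y_i,\rho_i)\le Ct\,\sigma(E_i)$. In view of \eqref{pairw}, we can apply Lemma \ref{points}(a) to the pair $(\sigma,w)$. It gives
$$\int_H|\Phi|\,d\sigma\le Ct\,m^{1/2}\sigma(H)^{1/2}.$$

Take $H=\{|\Phi|>\lambda\}$ with $\lambda=C_1\varkappa m^{1-1/q}$. If $C_1$ is large, \eqref{weak} shows that the last integral is at most $tm/8$. Then \eqref{lower} yields
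$$\frac{tm}8\le\int_{\{|\Phi|\le\lambda\}}|\Phi|\,d\sigma .$$
For $q=1$, the right-hand side is at most $C_1\varkappa\,\sigma(\R^n)$. For $q<1$, by \eqref{weak}, it is at most $C\lambda^{1-q}(\varkappa m)^q\le C\varkappa m^{2-1/q}$. In both cases the stated bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
(2) $\Rightarrow$ (1) Fix $f$ with $\int|f|v\,dx<\infty$, and fix $\varepsilon>0$. Divide $\R^n$ into equal cubes $I_i$ of diameter less than $\varepsilon$. Let $y_i$ be their centers, and put $a_i=\int_{I_i}f\,dx$ and $\rho_i=\varepsilon$. Omitting the terms with $a_i=0$, we have
\begin{equation}\label{mesh}
\sum_i|a_i|\,v(y_i,\varepsilon)\le\int|f|\,v\,dx .
\end{equation}
As the mesh tends to zero, $\Phi\to T_\varepsilon f$ at every point, by dominated convergence. Lemma \ref{points}(b) and Fatou's lemma give
$$\Vert T_\varepsilon f\Vert_{L^{1,\infty}(\sigma)}\le C(A+\tau)\int|f|\,v\,dx .$$
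Letting $\varepsilon\to0$, we obtain (1) with $\varkappa\le C(A+\tau)$.

\smallskip
(1) $\Rightarrow$ (3) Both (1) and \eqref{A} remain true if $\sigma$ is replaced by $\sigma_G$. Put $t=C_2(A+\varkappa)$, with $C_2$ large. Since $\M\sigma_G\le2^dA\le\eta t$, Lemma \ref{nec}(b) shows that, for every bounded Borel set $G$,
\begin{equation}\label{half}
\sigma(\{x\in G\colon\V\sigma_G(x)>t\})\le\tfrac12\sigma(G).
\end{equation}

We iterate this on level sets, much as the weak maximum principle is used in \cite{QV}. Fix $E$. For $\lambda\ge0$, consider the open set $\Omega_\lambda=\{\V\sigma_E>\lambda\}$, and put $G=E\cap\Omega_\lambda$. We claim that
\begin{equation}\label{maxp}
\V\sigma_E\le\V\sigma_G+\lambda+CA\quad\text{on }\Omega_\lambda .
\end{equation}
This is clear if $\Omega_\lambda=\R^n$. Otherwise, let $x\in\Omega_\lambda$, let $x'$ be a nearest point of the complement, and let $\rho=|x-x'|$. Split the integral $S_{r,R}\sigma_E(x)$ at radius $\rho$.

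The inner part involves only $\sigma_G$, so it is at most $v(x,r)\V\sigma_G(x)$ in absolute value. The outer part, if present, is $S_{s,R}\sigma_E(x)$ with $s=\max(r,\rho)$. By Lemma \ref{shift} and the inclusion $B(x,r)\subset B(x',2s)$,
\begin{align*}
|S_{s,R}\sigma_E(x)|&\le|S_{2s,2R}\sigma_E(x')|+C\theta(x,s)\\
&\le\lambda\,v(x',2s)+CA\,v(x,s)\le(\lambda+CA)\,v(x,r).
\end{align*}
This proves \eqref{maxp}.

With $\gamma=t+CA$, \eqref{half} and \eqref{maxp} give $\sigma(E\cap\Omega_{\lambda+\gamma})\le\frac12\sigma(E\cap\Omega_\lambda)$. Iterating from $\lambda=0$, we obtain (3) with $\gamma\le C(A+\varkappa)$.

\smallskip
(3) $\Rightarrow$ (2) We have $\V_Q\sigma\le\V\sigma_Q$ on $Q$. Integrating the distribution bound in (3) gives $\tau\le C\gamma$.

\smallskip
Finally, suppose $T$ is elliptic and (1) holds. Since $|K(\cdot,y)|\ge cr^{-d}$ on $B(y,r)\setminus\{y\}$, Lemma \ref{nec}(a) with one point gives $r^{-d}\sigma(B(y,r))\le C\varkappa\,v_*(y)$. This is \eqref{A} with $A=C\varkappa$. \qed

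\section{Weak-Type $(1,q)$-Inequality for $0<q<1$}

Below the endpoint, no testing on cubes is needed. For fractional integrals and $v\equiv1$, we have $\V\sigma=T\sigma$ and $\M\sigma=M_\alpha\sigma\le T\sigma$. In that case the next theorem reduces to the criterion of \cite{QV}.

\begin{theorem}\label{thm2}
Let $0<q<1$, and let $T$ be an elliptic operator of class {\rm(S)} or {\rm(F)}. For arbitrary weights $\sigma$ and $v$, the conditions below are equivalent.
\begin{enumerate}
\item Inequality \eqref{main} holds with some constant $\varkappa$.
\item $\V\sigma+\M\sigma\in L^{\frac q{1-q},\infty}(\sigma)$.
\end{enumerate}
The optimal $\varkappa$ is comparable to the norm $N$ of the function in {\rm(2)}.
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2) Restrict $\sigma$ to large balls and use Fatou's lemma. In this way we may assume that $\sigma$ has compact support.

Fix $t>0$. Each point $x$ of $\{\M\sigma>t\}$ is the center of a ball with $\sigma(B(x,r))>tr^dv(x,r)$. By Besicovitch's theorem, finitely many such balls $B_i=B(x_i,r_i)$, with overlap at most $C_n$, have a union of measure $m\ge\frac12\sigma(\{\M\sigma>t\})$. Choose $y_i\in B_i$ with $v_*(y_i)\le2v(x_i,r_i)$, and put $a_i=r_i^d$.

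By ellipticity, $\max_i|a_iK(\cdot,y_i)|\ge c$ a.e.\ on $\bigcup B_i$. Moreover, $\sum a_iv_*(y_i)\le Cm/t$. Lemma \ref{nec}(a) gives $m^{1/q}\le C\varkappa m/t$, and hence
$$\sigma(\{\M\sigma>t\})\le(C\varkappa/t)^{\frac q{1-q}} .$$
Combining this with Lemma \ref{nec}(b), we obtain the same bound for $\V\sigma$. Thus $N\le C\varkappa$.

\smallskip
(2) $\Rightarrow$ (1) For $t>0$, the set $G=\{\V\sigma+\M\sigma\le t\}$ is closed, and $\sigma(G^c)\le(N/t)^{\frac q{1-q}}$. We claim that
\begin{equation}\label{onG}
\Vert Tf\Vert_{L^{1,\infty}(\sigma_G)}\le Ct\int|f|\,v\,dx .
\end{equation}
We may assume $G\ne\emptyset$. Fix $\varepsilon>0$, and take $y_i$ and $a_i$ as in \eqref{mesh}. This time put $\rho_i=\max(\varepsilon,\dist(y_i,G))$. On $G$, this choice gives the same function $\Phi$ as $\rho_i=\varepsilon$.

Pick $x_i\in G$ with $|x_i-y_i|\le\rho_i$. By the definition of $G$ and \eqref{theta},
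$$\theta(x_i,2\rho_i)+\sup_{2\rho_i\le s<R}|S_{s,R}\sigma(x_i)|\le t\,v(x_i,2\rho_i)\le t\,v(y_i,\varepsilon).$$
Lemmas \ref{shift} and \ref{large} now give $w(y_i,\rho_i)\le Ct\,v(y_i,\varepsilon)$. By \eqref{pairw}, Lemma \ref{points}(b) applies to the pair $(\sigma,w)$. Together with \eqref{mesh}, it yields
$$\Vert\Phi\Vert_{L^{1,\infty}(\sigma)}\le Ct\int|f|\,v\,dx .$$
Letting the mesh and then $\varepsilon$ tend to zero, we obtain \eqref{onG}.

Normalize $\int|f|v\,dx=1$. For all $t,\lambda>0$, we then have
$$\sigma(\{|Tf|>\lambda\})\le\Big(\frac Nt\Big)^{\frac q{1-q}}+\frac{Ct}\lambda .$$
The choice $t=N^q\lambda^{1-q}$ bounds the right-hand side by $C(N/\lambda)^q$. Hence (1) holds with $\varkappa\le CN$.
\end{proof}

\end{document}
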